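\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Rc}{\mathcal{R}}

\title{An Inexact Feasible Quantum Interior Point Method for Linear Optimization with Near-Optimal Query Complexity and No Condition Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The running times of known quantum interior point methods for Linear Optimization (LO) contain either condition numbers or high powers of the dimension. We give an inexact feasible method that avoids both. Consider an LO problem with $m$ equality constraints, $n$ variables, at most $d$ nonzeros per column, and subdeterminants bounded by $2^L$. The method finds an exact optimal solution with $\Ot(\sqrt m\,L)$ iterations, $\Ot(\sqrt{mn}\,L)$ quantum queries to columns, and time $\Ot((d\sqrt{mn}+m^{2.5})L)$. The query bound is optimal in $m$ and $n$ up to logarithmic factors, which proves a conjecture of Apers and Gribling. The method follows a central path on which every column carries a random multiplicity. Only $\Ot(m)$ columns matter at a time, and new ones arrive slowly enough to be collected by Grover search. We also prove that the dependence on precision cannot be removed: for sufficiently large $n$, solving an LO problem to $L$ bits takes $\tilde\Omega(\sqrt{mn\min\{L,m\}})$ queries.
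\end{abstract}

\section{Introduction}
Interior Point Methods (IPMs) spend most of their time on linear algebra, so they are a natural target for quantum acceleration. Quantum IPMs (QIPMs), beginning with \cite{KP}, hand their Newton systems to a Quantum Linear System Algorithm (QLSA). The resulting directions are inexact, and the running time depends on condition numbers. This paper develops a QIPM that tolerates the inexactness and has no such dependence. We start with the problem and the model of computation.

\begin{definition}[Linear Optimization Problem: Standard Form]\label{def:LO}
Let $m\le n$, $b\in\R^m$ and $c\in\R^n$. Let $A\in\R^{m\times n}$ have columns $a_1,\dots,a_n$, each with at most $d$ nonzeros. The primal and dual problems are
\[
\text{(P)}\quad \min\{c^Tx: Ax=b,\ x\ge0\},\qquad\qquad
\text{(D)}\quad \max\{b^Ty: A^Ty+s=c,\ s\ge0\}.
\]
We write $\mathcal{PD}$ for the set of feasible triples $(x,y,s)$, and $\Yc=\{y:A^Ty\le c\}$.
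\end{definition}

For integer data, $L\ge\log_2(2n)$ is a given integer such that all subdeterminants of $\left(\begin{smallmatrix}A&b\\c^T&0\end{smallmatrix}\right)$ are at most $2^L$ in absolute value. The binary length of the input is a valid choice, and usually a much larger one than necessary. The notation $\Ot$ suppresses factors polylogarithmic in $n$ and $L$. The norms $\|\cdot\|$ and $\|\cdot\|_F$ are the 2-norm and the Frobenius norm.

The vector $b$ is given explicitly. A \emph{column query} returns $(a_i,c_i)$ and may be made in superposition over $i$. It is the row query of papers that take (D) as the primal problem. \emph{Time} charges $d$ for a column query, and one unit for a gate, an access to quantum random access memory (QRAM), an arithmetic operation, a square root, or a Gaussian draw.

Mohammadisiahroudi, Fakhimi, Wu and Terlaky \cite{MFWT} introduced an Inexact Feasible IPM (IF-IPM) with $\Oc(\sqrt nL)$ iterations. Their main result combines it with a QLSA and iterative refinement, and bounds the time to an exact solution by
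\begin{equation}\label{eq:source}
\Ot\big(n^{2.5}L\,\kappa_Q^2\|Q\|\,\omega^5\big).
\end{equation}
Here $Q$ is built from $A$ and a basis of its null space, $\kappa_Q$ is its condition number, and $\omega$ bounds the norms of the iterates. Further work in this direction \cite{MWACT,WSMT} led to \cite{MWSYT}, which reports $\Ot(n^{1.5}L\kappa_0)$ QRAM queries and $\Oc(n^2L)$ arithmetic operations, with $\kappa_0$ the condition number of the first Newton system. These parameters can be exponential in $L$. Moreover, the solutions of refining problems can grow exponentially, at least for solvers that return basic solutions \cite{GN}.

A second line of work avoids condition numbers by using Grover search. Apers and Gribling \cite{AG} gave a QIPM that makes $\Ot(m^5\sqrt n)$ queries, where factors depending on the precision are omitted. They also observed that the cutting plane method of \cite{LSW} needs only $\Ot(m\sqrt n)$ queries and time $\Ot(dm\sqrt n+m^3)$. To our knowledge these are the best previous bounds of this kind. Building on \cite{vAGGW}, they proved a lower bound of $\Omega(\sqrt{mn})$ queries and conjectured that it is tight. Quantum versions of Clarkson's algorithm make $\Ot(m^3\sqrt n)$ \cite{OV} and $\Ot(m^2\sqrt n)$ \cite{LAIF} queries, independently of the precision. Classically, $\Ot(\sqrt mL)$ iterations suffice \cite{LS}. The best running time is $\Ot((mn+m^{2.5})L)$ for $n\gg m$ \cite{BLLSSSW}, and essentially that of matrix multiplication for $n\approx m$ \cite{CLS}.

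Our main result, Theorem~\ref{thm:exact}, finds an exact optimal solution with
\[
\Ot\big(\sqrt{mn}\,L\big)\ \text{column queries}\qquad\text{and}\qquad \Ot\big((d\sqrt{mn}+m^{2.5})L\big)\ \text{time}.
\]
For every $m\le n$ the time is $\Ot(n^{2.5}L)$, so the factor $\kappa_Q^2\|Q\|\omega^5$ disappears from \eqref{eq:source}. The time bound is never worse than that of \cite{BLLSSSW}, and it is polynomially better when $n\ge m^{1.5+\Omega(1)}$. Theorem~\ref{thm:approx} is the version for real data, and it proves the conjecture of \cite{AG}. One might hope for $\Ot(\sqrt{mn})$ queries with no dependence on the precision. Theorem~\ref{thm:lower} shows that this is impossible.

The main idea is to give each column a random, heavy-tailed multiplicity in the barrier. We show that, in expectation, only $\Ot(m)$ columns then have non-negligible weight at any one time, and only $\Oc(4^j)$ new ones appear during $2^j$ iterations. Grover search finds $4^j$ columns with $\Ot(2^j\sqrt n)$ queries. Hence every time scale costs $\Ot(\sqrt n)$ queries per iteration.

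Several ingredients are borrowed. Without the multiplicities, our barrier is the Lewis weight barrier of \cite{LS}, written in terms of an ellipsoid as in \cite{CP}. Damped iterations for Lewis weights appear in \cite{FLPS}. The dyadic schedule comes from lazy inverse maintenance \cite{CLS}, and its spectral form from \cite{JKLPS}. Grover search over implicitly defined samples is used in \cite{AdW,AG}, and \cite{AG} proposes amortizing it over the iterations. The memorylessness of exponential shifts is exploited in \cite{MPX}, and for nearly tight constraints in \cite{BH}. The randomly weighted path and the counting argument of Section~\ref{sec:count} appear to be new.

Section~\ref{sec:ipm} presents the method and its convergence. Section~\ref{sec:count} counts the columns that it needs, and Section~\ref{sec:quantum} gives the quantum implementation. Section~\ref{sec:embed} supplies a starting point and proves the main theorems. Section~\ref{sec:lower} contains the lower bound, and Section~\ref{sec:concl} compares the bounds and states what remains open.

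\section{Inexact Feasible IPM}\label{sec:ipm}
In Sections~\ref{sec:ipm}--\ref{sec:quantum} we assume that $m\ge2$, that no column is zero, and that $\Yc$ is bounded with nonempty interior. Let $\Lambda$ be the least power of two with $\Lambda\ge\max\{256,8\log_2n\}$, and put
\begin{gather*}
q=2\Lambda^2,\qquad \gamma=\frac1{11q},\qquad \theta=\frac1{2000q},\qquad \varepsilon=\frac{\gamma\theta}{1000},\qquad \eta=\frac{\gamma\theta}{30\sqrt m},\\
J=\lceil\tfrac12\log_2m\rceil,\qquad \tau_j=\frac{2^{-\Lambda/2-4j}}{36q}\quad(0\le j\le J).
\end{gather*}
These choices give $n\tau_0\le10^{-12}q^{-3}$ and $\Lambda/2+4J\le\Lambda$.

\subsection{A Randomly Weighted Central Path}
Fix a set $\Ic$ of $\Oc(m)$ \emph{permanent} columns, and let $\xi_i=q$ for $i\in\Ic$. For $i\notin\Ic$, draw independent $\xi_i\in\{0,\dots,\Lambda^2\}$ with
\[
\Pr[\xi_i\ge k]=(1-1/\Lambda)^k,\qquad 0\le k\le\Lambda^2 .
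\]
The $\xi_i$ are drawn only once. Their distribution is not used before Section~\ref{sec:count}, and the present section holds for every real $\xi\in[0,q]^n$.

A \emph{point} is a pair $z=(y,E)$ with $s=c-A^Ty>0$ and $E\succ0$. It describes an ellipsoid centered at $y$. Define
\[
\ell_i=a_i^TEa_i,\qquad v_i=\ln\frac{\ell_i}{s_i^2},\qquad w_i=2^{\xi_i}e^{qv_i},\qquad u_i=\frac{E^{1/2}a_i}{\sqrt{\ell_i}},\qquad H=\sum_iw_iu_iu_i^T .
\]
The $u_i$ are unit vectors, and we call $w_i$ the \emph{weight} of column $i$. For $t>0$, let
\[
F_t(z)=-t\,b^Ty-\ln\det E+\frac1q\sum_iw_i .
\]
We write a displacement from $z$ as $\Delta=(E^{1/2}h,\,E^{1/2}ZE^{1/2})$ with $Z$ symmetric, and set $\|\Delta\|_z^2=\|h\|^2+\|Z\|_F^2$. In the coordinates $(h,Z)$, the gradient of $F_t$ at $z$ is
\begin{equation}\label{eq:grad}
g_t(z)=\Big(E^{1/2}\Big(2\sum_i\frac{w_ia_i}{s_i}-tb\Big),\ H-I\Big).
\end{equation}
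Our neighborhood of the central path is $\Nc_t=\{z:\|g_t(z)\|\le\theta\}$.

\begin{lemma}\label{lem:path}
For every $t>0$, the function $F_t$ has exactly one critical point $z(t)$. Its weights $w_i(t)$ sum to $m$. If $t'=(1+\lambda)t$ with $\lambda\ge0$, then
\begin{equation}\label{eq:cross}
\sum_i\big(w_i(t')-w_i(t)\big)\ln\frac{w_i(t')}{w_i(t)}\le qm\lambda^2 .
\end{equation}
\end{lemma}
\begin{proof}
The $a_i$ span $\R^m$ and the slacks are bounded, so $\sum_iw_i$ is at least a constant times $\|E\|^q$. On a sublevel set of $F_t$, therefore, $E$ stays in a compact set of positive definite matrices, and each $s_i$ is bounded away from zero. Hence a minimizer exists. At a critical point $H=I$, and taking traces gives $\sum_iw_i=m$.

Let $z$ and $z'$ be critical for $t$ and $t'$, and let $Y=E^{-1/2}E'E^{-1/2}$. By concavity of the logarithm,
\[
\sum_iw_i\ln\frac{\ell_i'}{\ell_i}=\sum_iw_i\ln(u_i^TYu_i)\ge\sum_iw_i\,u_i^T(\ln Y)u_i=\ln\det E'-\ln\det E .
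\]
Exchanging $z$ and $z'$ and adding, we get $\sum_i(w_i'-w_i)\ln(\ell_i'/\ell_i)\le0$. Put $\varrho_i=s_i'/s_i$. The first component of \eqref{eq:grad} vanishes at both points, so
\[
2\sum_iw_i'(1/\varrho_i-1)=t'b^T(y'-y)=2(1+\lambda)\sum_iw_i(1-\varrho_i).
\]
Using $\ln(1/\varrho)\le1/\varrho-1$, we obtain
\[
\sum_i(w_i'-w_i)(v_i'-v_i)\le2\sum_iw_i\ln\varrho_i+2\sum_iw_i'\ln\frac1{\varrho_i}
\le2\sum_iw_i\big[\ln\varrho_i+(1+\lambda)(1-\varrho_i)\big].
\]
The bracket is at most $\lambda-\ln(1+\lambda)\le\lambda^2/2$, which proves \eqref{eq:cross}.

If $\lambda=0$, every term on the left is nonnegative, and the bracket is negative unless $\varrho_i=1$. So $s'=s$ and $w'=w$, hence $y'=y$ and $\ell'=\ell$. Finally $E'=E$, because $E^{-1}=\sum_iw_ia_ia_i^T/\ell_i$ at a critical point.
\end{proof}

The Hessian of $F_t$ does not depend on $t$. It is well conditioned at every \emph{balanced} point, by which we mean a point with $0.9I\preceq H\preceq1.1I$.

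\begin{lemma}\label{lem:balanced}
At a balanced point $z$, the following statements hold.
\begin{enumerate}
\item[(a)] $\ell_i\le1.01s_i^2$ and $\|\nabla v_i\|^2\le6$ for all $i$, with the gradient taken in the coordinates $(h,Z)$.
\item[(b)] $\sum_{i:\,w_i\ge1/(10n)}w_ie^{v_i}u_iu_i^T\succeq0.36I$.
\item[(c)] $\frac16\|\Delta\|_z^2\le\nabla^2F_t(z)[\Delta,\Delta]\le10q\|\Delta\|_z^2$.
\item[(d)] If all $|\epsilon_i|\le1$, then $\|2\sum_i\epsilon_iw_iE^{1/2}a_i/s_i\|\le2.3\sqrt m$ and $\|\sum_i\epsilon_iw_iu_iu_i^T\|_F\le1.1\sqrt m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha_i=u_i^TZu_i$ and $\beta_i=e^{v_i/2}u_i^Th$. The first and second derivatives of $v_i$ along $\Delta$ are $\alpha_i+2\beta_i$ and $2\beta_i^2-\alpha_i^2$. We have $\frac12w_i^{1/q}\le e^{v_i}\le w_i^{1/q}$ and $w_i\le\|H\|\le1.1$, which gives (a).

If $w_i\ge1/(10n)$, then $e^{v_i}\ge0.45$. The other columns contribute at most $0.1I$ to $H$, and (b) follows.

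For (c), we compute
\[
\nabla^2F_t[\Delta,\Delta]=\|Z\|_F^2+\sum_iw_i\big[q(\alpha_i+2\beta_i)^2-\alpha_i^2+2\beta_i^2\big].
\]
Here $\sum_iw_i\alpha_i^2\le\operatorname{tr}(Z^2H)\le1.1\|Z\|_F^2$. By (a) and (b), $0.36\|h\|^2\le\sum_iw_i\beta_i^2\le1.12\|h\|^2$. The bracket is at most $2q\alpha_i^2+(8q+2)\beta_i^2$. Since $\alpha^2\le5(\alpha+2\beta)^2+5\beta^2$, it is at least $\frac34(\beta_i^2-\alpha_i^2)$. This proves (c).

The first bound in (d) follows from the Cauchy--Schwarz inequality, $\sum_iw_i\le1.1m$, and the upper bound on $\sum_iw_i\beta_i^2$. The second follows from $\|H\|\le1.1$.
\end{proof}

\begin{lemma}\label{lem:ball}
Let $z\in\Nc_t$ and $\rho=\|z'-z\|_z\le20\theta$. Then $z'$ is a balanced point, and $\ln w_i$ and $\ln(w_i/\ell_i)$ change by at most $3.1q\rho$ from $z$ to $z'$. In the coordinates at $z$, the Hessian at $z'$ lies between $\frac17I$ and $11qI$. Moreover, $w_i(z)/w_i(t)\in[0.98,1.02]$ for all $i$.
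\end{lemma}
\begin{proof}
The point $z$ is balanced by \eqref{eq:grad}. We have $(1-\rho)E\preceq E'\preceq(1+\rho)E$, and $|s_i'/s_i-1|\le1.01\rho$ by Lemma~\ref{lem:balanced}(a). This gives the bound $3.1q\rho$, which is at most $0.031$. So $\sum_iw_i'a_ia_i^T/\ell_i'$ is within a factor $e^{0.04}$ of $E'^{-1}$, and $z'$ is balanced. The norms at $z$ and $z'$ agree up to a factor $1\pm\rho$, so the Hessian bounds follow from Lemma~\ref{lem:balanced}(c).

Let $\hat z$ minimize $F_t$ on the ball of radius $20\theta$ about $z$. Strong convexity gives $\frac17\|\hat z-z\|_z^2\le\theta\|\hat z-z\|_z$, so $\|\hat z-z\|_z\le7\theta$. Thus $\hat z$ is interior to the ball, and $\hat z=z(t)$. The last claim is the case $\rho\le7\theta$ of the first.
\end{proof}

\subsection{IF-IPM}
The method stores $E$ implicitly, as $E=(\sum_ip_ia_ia_i^T)^{-1}$ for a sparse vector $p\ge0$. It computes its steps from a \emph{working set} $\Wc$ of columns. The \emph{level} $j(k)$ of iteration $k$ is the largest $j\le J$ such that $2^j$ divides $k$. Iterations of higher level use a lower threshold, and so collect columns further in advance.

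\begin{algorithm}[ht]
\caption{Short-step IF-IPM with a working set}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE $\zeta,t_0>0$ and $(y^0,p^0)$ with $z^0\in\Nc_{t_0}$, $\operatorname{supp}p^0\subseteq\Ic$, and $p_i^0\ell_i\le2w_i$ for all $i$
\FOR{$k=0,1,2,\dots$}
\STATE $j\gets j(k)$. If $j=J$, then $\Wc\gets\Ic$.
\STATE Fix implicit estimates $\hat w_i\in[\frac23,\frac32]\,w_i(z^k)$ for all $i$. Add to $\Wc$ every $i$ with $\hat w_i\ge2\tau_j$.\label{st:search}
\STATE If $t_k\ge3m/\zeta$, return the solution given by Lemma~\ref{lem:primal}.
\STATE For $i\in\Wc$, find $\tilde\ell_i$ with $|\tilde\ell_i/\ell_i-1|\le\varepsilon/(10q\sqrt m)$, and set $\tilde w_i=2^{\xi_i}(\tilde\ell_i/s_i^2)^q$.\label{st:lev}
\STATE Find $\Delta y$ with $\|E^{-1/2}\Delta y-E^{1/2}(t_kb-2\sum_{i\in\Wc}\tilde w_ia_i/s_i)\|\le\varepsilon$.\label{st:solve}
\STATE $p_i^{k+1}\gets(1-\gamma)p_i^k+\gamma\tilde w_i/\tilde\ell_i$ for $i\in\Wc$, and $p_i^{k+1}\gets0$ for $i\notin\Wc$.
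\STATE $y^{k+1}\gets y^k+\gamma\Delta y$ and $t_{k+1}\gets(1+\eta)t_k$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Suppose that $z^k\in\Nc_{t_k}$. By Lemma~\ref{lem:ball}, after Step~\ref{st:search} we have
\begin{equation}\label{eq:search}
\begin{aligned}
i\notin\Wc\ &\Longrightarrow\ w_i(z^k)<3\tau_j\ \text{ and }\ w_i(t_k)<4\tau_j,\\
i\text{ has just been added}\ &\Longrightarrow\ w_i(t_k)\ge\tau_j .
\end{aligned}
\end{equation}

\subsection{Polynomial Convergence of IF-IPM}
The next lemma shows that the iterates stay in the neighborhood. In particular they satisfy all $n$ dual constraints, although each step is inexact and ignores most of them.

\begin{lemma}\label{lem:step}
For every $k$, we have $z^k\in\Nc_{t_k}$ and $p_i^k\ell_i\le2w_i$ for all $i$. Also,
\[
\|(E^k)^{1/2}(E^{k+1})^{-1}(E^k)^{1/2}-I\|_F\le2\gamma\theta .
\]
\end{lemma}
\begin{proof}
We use induction, writing $z,t$ for $z^k,t_k$ and $z^+$ for $z^{k+1}$. Let $g=g_t(z)$ and $h=E^{-1/2}\Delta y$. The update of $p$ gives $E^{1/2}(E^+)^{-1}E^{1/2}=I+\gamma X$, where
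\[
X=\sum_{i\in\Wc}\tilde w_i\frac{\ell_i}{\tilde\ell_i}u_iu_i^T-I-\frac{1-\gamma}{\gamma}\sum_{i\notin\Wc}p_i\ell_i\,u_iu_i^T .
\]
The pair $(-h,X)$ differs from $g$ for three reasons.
\begin{itemize}
\item The numbers $\tilde w_i$ and $\tilde w_i\ell_i/\tilde\ell_i$ approximate $w_i$ with relative error at most $\varepsilon/(5\sqrt m)$. By Lemma~\ref{lem:balanced}(d), this contributes at most $\varepsilon$.
\item By \eqref{eq:search} and $p_i\ell_i\le2w_i$, the columns outside $\Wc$ contribute at most $(4+2/\gamma)3n\tau_0\le\varepsilon$.
\item Step~\ref{st:solve} contributes at most $\varepsilon$.
\end{itemize}
So $\|(-h,X)-g\|\le3\varepsilon$ and $\|X\|_F\le1.01\theta$, which proves the displayed claim. In the coordinates at $z$,
\[
z^+-z=\big(\gamma h,\ (I+\gamma X)^{-1}-I\big)=-\gamma(g+g'),\qquad \|g'\|\le3\varepsilon+2\gamma\|X\|_F^2\le\frac{\gamma\theta}{100}.
\]
Hence $\|z^+-z\|_z\le2\gamma\theta$, and Lemma~\ref{lem:ball} applies along the whole segment.

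Let $\bar H$ be the average Hessian on this segment, so that $\frac17I\preceq\bar H\preceq\gamma^{-1}I$. In the coordinates at $z$, the gradient of $F_t$ at $z^+$ equals $(I-\gamma\bar H)g-\gamma\bar Hg'$. Passing to the coordinates at $z^+$ multiplies its norm by at most $1+2\gamma\theta$. Therefore
\[
\|g_t(z^+)\|\le(1+2\gamma\theta)\Big(1-\frac\gamma7+\frac\gamma{100}\Big)\theta\le\Big(1-\frac\gamma{10}\Big)\theta .
\]
By \eqref{eq:grad} and Lemma~\ref{lem:balanced}(d), $\|t(E^+)^{1/2}b\|\le3\sqrt m$. Replacing $t$ by $(1+\eta)t$ thus adds at most $3\sqrt m\,\eta=\gamma\theta/10$ to the norm of the gradient, and $z^+\in\Nc_{t_{k+1}}$.

Finally, $p_i^+\le(2-0.9\gamma)w_i/\ell_i$. The ratio $w_i/\ell_i$ changes by a factor of at most $e^{6.2q\gamma\theta}=e^{0.0031\gamma}$, so $p_i^+\ell_i^+\le2w_i^+$.
\end{proof}

\begin{lemma}\label{lem:primal}
Let $z\in\Nc_t$, and suppose that $w_i\le3\tau_0$ for all $i$ outside a set $\Wc$. By solving one $m\times m$ linear system, we obtain $x$ supported on $\Wc$ with $(x,y,s)\in\mathcal{PD}$ and $x^Ts\le3m/t$.
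\end{lemma}
\begin{proof}
Put $x_i^0=2w_i/(ts_i)$ on $\Wc$ and $x_i^0=0$ elsewhere. Then $t\|E^{1/2}(b-Ax^0)\|\le\theta+7n\tau_0\le2\theta$. Let $G=\sum_ix_i^0a_ia_i^T/s_i$. Lemma~\ref{lem:balanced}(b) gives $E^{1/2}GE^{1/2}\succeq(0.72/t)I$, so $f=G^{-1}(b-Ax^0)$ satisfies $\|E^{-1/2}f\|\le3\theta$. Set $x_i=x_i^0(1+a_i^Tf/s_i)$. Then $Ax=b$. Since $|a_i^Tf/s_i|\le4\theta$, we have $x\ge0$ and $x^Ts\le(1+4\theta)\,2.2m/t\le3m/t$.
\end{proof}

Together, the two lemmas give the iteration bound.

\begin{theorem}\label{thm:iter}
Algorithm~\ref{alg:main} stops after $T=\Oc\big(\sqrt m\,\log^4n\,\log(2+m/(\zeta t_0))\big)$ iterations. It returns $(x,y,s)\in\mathcal{PD}$ with $x^Ts\le\zeta$ and $\operatorname{supp}x\subseteq\Wc$.
\end{theorem}

\section{Analyzing the Working Set}\label{sec:count}
Inequality \eqref{eq:cross} bounds the number of columns whose weight is large and changes substantially. The algorithm, however, must collect columns while their weights are still tiny. The random exponents let us pass from the first kind of column to the second.

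\subsection{Sensitivity of a Weight}
As long as a weight is small, raising its exponent hardly moves the central path.

\begin{lemma}\label{lem:sens}
Fix $t$ and $i$. Suppose that $\xi_i$ is raised by $K\ge0$ within $[0,q]$, and that this changes $w_i(t)$ from $w$ to $w^+$. Then
\[
\frac{2^{-K}}{w}\le\frac1{w^+}\le\frac{2^{-K}}{w}+36q .
\]
\end{lemma}
\begin{proof}
The critical point is unique and its Hessian $\mathcal H$ is positive definite. By the implicit function theorem, $z(t)$ is smooth in $\xi_i$, with derivative $-(\ln2)\,w_i\mathcal H^{-1}\nabla v_i$. Hence
\[
\frac{d\ln w_i}{d\xi_i}=(\ln2)\big(1-qw_i\,\nabla v_i^T\mathcal H^{-1}\nabla v_i\big).
\]
By Lemma~\ref{lem:balanced}(a) and (c), $0\le\nabla v_i^T\mathcal H^{-1}\nabla v_i\le36$. So $2^{\xi_i}/w_i$ is nondecreasing in $\xi_i$, while $2^{\xi_i}(1/w_i-36q)$ is nonincreasing. Both inequalities follow.
\end{proof}

\subsection{The Number of Entering Columns}
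\begin{lemma}\label{lem:count}
Let $\tau=2^{-K}/(36q)$ for an integer $0\le K\le\Lambda$, and let $t'=(1+\lambda)t$ with $\lambda\ge0$. Then
\begin{align*}
\Ex\,\#\{i\notin\Ic:w_i(t')\ge\tau\}&\le288qm+1,\\
\Ex\,\#\{i\notin\Ic:w_i(t')\ge\tau,\ w_i(t)\le\tau/4\}&\le864q^2m\lambda^2+1 .
\end{align*}
\end{lemma}
\begin{proof}
Let $\mathcal A_i$ be the event that $i$ belongs to the second set. Let $\mathcal B_i$ be the event that
\[
w_i(t')\ge\frac1{72q}\qquad\text{and}\qquad w_i(t)\le\frac1{144q}.
\]
Suppose that $\xi\in\mathcal A_i$ and $\xi_i\le\Lambda^2-\Lambda$. By Lemma~\ref{lem:sens}, raising $\xi_i$ by $K$ produces an outcome in $\mathcal B_i$. This map is injective, and it multiplies the probability of an outcome by at least $(1-1/\Lambda)^K\ge1/4$. Thus
\[
\Pr[\mathcal A_i]\le4\Pr[\mathcal B_i]+\Pr[\xi_i>\Lambda^2-\Lambda]\le4\Pr[\mathcal B_i]+1/n .
\]
All terms of \eqref{eq:cross} are nonnegative. If $\mathcal B_i$ occurs, the $i$th term is at least $(\ln2)/(144q)\ge1/(216q)$. So for every $\xi$, at most $216q^2m\lambda^2$ of the events $\mathcal B_i$ occur. Summing over $i$ proves the second bound.

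For the first bound, drop the conditions at $t$. Since the weights sum to $m$, at most $72qm$ of them are as large as $1/(72q)$.
\end{proof}

\begin{theorem}\label{thm:count}
There are functions $N_k$ of $\xi$ alone such that, whatever admissible estimates Algorithm~\ref{alg:main} uses, iteration $k$ adds at most $N_k$ columns to $\Wc$. They satisfy $\Ex N_k\le2\cdot4^{j}$ if $j=j(k)<J$, and $\Ex N_k\le288qm+1$ if $j(k)=J$. In every iteration, $|\Wc|$ is bounded by a function of $\xi$ with expectation $\Oc(qm)$.
\end{theorem}
\begin{proof}
If $j(k)=J$, use \eqref{eq:search} and the first bound of Lemma~\ref{lem:count}.

Let $j=j(k)<J$. Iteration $k^-=k-2^j$ has level at least $j+1$, and no column has left $\Wc$ since then. By \eqref{eq:search}, a column added at iteration $k$ satisfies $w_i(t_k)\ge\tau_j$ and $w_i(t_{k^-})<4\tau_{j+1}=\tau_j/4$. Let $N_k$ count the columns outside $\Ic$ with these two properties. The second bound of Lemma~\ref{lem:count}, with $\lambda\le2^{j+1}\eta$, gives $\Ex N_k\le4^j+1$.

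Between two resets there are $2^{J-1-j}$ iterations of level $j<J$. So the expected total is $\Oc(qm+4^J)=\Oc(qm)$.
\end{proof}

\section{IF-QIPM with Grover Search and QLSAs}\label{sec:quantum}
Grover search implements Step~\ref{st:search}, and a QLSA implements Step~\ref{st:lev}. In this section $\Ot$ also suppresses factors polylogarithmic in $T$. Every randomized subroutine is run with failure probability inverse polynomial in $nT$. We use the following known results.
\begin{enumerate}
\item[(T1)] All $N$ solutions of a predicate on $\{1,\dots,n\}$ can be listed, without knowing $N$, using $\Ot(\sqrt{n(N+1)})$ evaluations and as much additional time \cite{BBHT,AdW}.
\item[(T2)] Let $U$ have full row rank and singular values in $[\frac12,2]$. Store $U$ and a vector $u$ in QRAM data structures, which take nearly linear time to build. Then $u^T(UU^T)^{-1}u$ can be estimated with relative error $\epsilon$ in time $\Ot(\|U\|_F/\epsilon)$ \cite{CGJ}.
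\item[(T3)] A quantum algorithm that runs in time $\mathcal T$ with coherent access to a uniformly random string can be simulated in time $\Ot(\mathcal T)$ without the string, with the same output distribution and the same queries to the input \cite{AdW}.
\item[(T4)] Square matrices of order $r$ can be multiplied in time $\Oc(r^{2.5})$ \cite{CW}. By splitting into blocks, a product with dimensions $m,n',r$, where $r\le m\le n'$, costs $\Oc(mn'\sqrt r)$. Gaussian elimination, Cholesky factorization and orthonormalization reduce to such products \cite{BHop}.
\item[(T5)] Let $C\in\R^{m\times m}$ be within $\epsilon$ of a matrix of rank $r$. Let $V$ be an orthonormal basis for the range of $CG$, where $G$ is Gaussian with $r+r'$ columns and $r'\ge4$. Then $\|C-VV^TC\|=\Oc(m\epsilon)$ with probability $1-\Oc(e^{-r'})$ \cite{HMT}.
\end{enumerate}

\subsection{Maintaining a Preconditioner}
Let $n_k\ge m$ be the size of $\Wc\cup\operatorname{supp}p^k$ after Step~\ref{st:search}. By Theorem~\ref{thm:count}, it is bounded by a function of $\xi$ with expectation $\Ot(m)$. We maintain a matrix $B$ together with the vectors $B^Ta_i$ for these $n_k$ columns. Let $U$ have the columns $\sqrt{p_i}\,B^Ta_i$, and put
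\[
M=UU^T=B^TE^{-1}B .
\]
The matrix $M$ is applied through $U$ and is not formed.

\begin{lemma}\label{lem:precond}
We can keep $\|M-I\|\le1/2$ at all times. An iteration $k$ of level $j$ spends time $\Ot(2^jmn_k+m^2\sqrt{N_k}+m^{1.5}N_k)$ on this.
\end{lemma}
\begin{proof}
The last two terms pay for computing $B^Ta_i$ for the new columns, by (T4). It remains to describe the correction of $B$, which is made at the start of each iteration.

Put $\sigma=1/(4J)$ and $\epsilon_0=3\gamma\theta\le\sigma/4$. Let $\Kc_j$ be the set of symmetric $M$ with $\|M-I\|\le(J-j)\sigma$, and measure distances in the Frobenius norm. The correction at level $j$ will have two properties:
\begin{enumerate}
\item[(i)] it leaves $M$ within $\epsilon_0$ of $\Kc_j$;
\item[(ii)] it increases the distance from $M$ to each $\Kc_{j'}$ by at most $\epsilon_0$.
\end{enumerate}
By Lemma~\ref{lem:step}, an update of $p$ moves $M$ by at most $\frac32\cdot2\gamma\theta=\epsilon_0$. Since $\Kc_j\subseteq\Kc_0$, property (i) then gives $\|M-I\|\le\frac14+2\epsilon_0\le\frac12$ at all times.

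At level $J$ we recompute $B$ by Cholesky factorization, so that $M=I$. This takes time $\Oc(m^{1.5}n_k)$.

Let $j<J$. Apply (i) to iteration $k-2^j$ and (ii) to the iterations since. This shows that $M$ is within $2^{j+1}\epsilon_0$ of $\Kc_{j+1}$. Hence at most $(2^{j+2}\epsilon_0/\sigma)^2\le4^j$ eigenvalues $\lambda$ of $M$ satisfy $|\lambda-1|>(J-j-\frac12)\sigma$.

Let $\epsilon'$ be a sufficiently small inverse power of $mq$. There is a polynomial $\chi$ of degree $\Ot(1)$ that maps $[\frac12,\frac32]$ into $[0,1]$ and satisfies, on this interval,
\[
\chi(\lambda)\le\epsilon'\ \text{ if }|\lambda-1|\le(J-j-\tfrac12)\sigma,\qquad
\chi(\lambda)\ge1-\epsilon'\ \text{ if }|\lambda-1|\ge(J-j)\sigma ;
\]
see the approximation of the rectangle function in \cite{GSLW}. Put $C=\chi(M)(M^{-1/2}-I)$. Replacing $B$ by $B(I+C)$ would replace each eigenvalue $\lambda$ by
\[
\big(\chi(\lambda)+(1-\chi(\lambda))\sqrt\lambda\big)^2 .
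\]
This number lies between $\lambda$ and $1$. It is within $\Oc(\epsilon')$ of $1$ whenever $|\lambda-1|\ge(J-j)\sigma$. So this ideal correction satisfies (i) and (ii), with $\Oc(\sqrt m\epsilon')$ in place of $\epsilon_0$.

The matrix $C$ is within $\epsilon'$ of rank $4^j$. Replace $M^{-1/2}$ in $C$ by its Taylor polynomial of accuracy $\epsilon'$, and call the result $C_1$. Use (T5) to find $V$ for $C_1$ with $4^j+\Ot(1)$ columns, taking $V=I$ if this number exceeds $m$. Then set $B\gets B(I+VV^TC_1)$. The new $M$ differs from the ideal one by $\operatorname{poly}(m)\epsilon'$, so (i) and (ii) hold. Computing $V$ and updating $B$ and the stored vectors takes $\Ot(1)$ products, each of cost $\Ot(2^jmn_k)$ by (T4).
\end{proof}

\subsection{Total Complexity of IF-QIPM}
\begin{theorem}\label{thm:impl}
Let $T\ge\sqrt m$ bound the number of iterations. Algorithm~\ref{alg:main} has a quantum implementation that makes $\Ot(\sqrt n\,T)$ column queries and runs in time $\Ot((d\sqrt n+m^2)T)$. With probability at least $0.95$, it returns the solution of Theorem~\ref{thm:iter} and ends with $|\Wc|=\Ot(m)$.
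\end{theorem}
\begin{proof}
At first we read $\xi$ from a random string, using $\Ot(1)$ bits per column. Note that $E=BM^{-1}B^T$, and so $\ell_i=\|M^{-1/2}B^Ta_i\|^2$.

\emph{Step~\ref{st:search}.} Let $\pi(M)$ be a Taylor approximation of $M^{-1/2}$, and let $G$ be a fresh normalized Gaussian matrix with $\Oc(q^2\log(nT))$ rows. We compute $G\pi(M)B^T$ in time $\Ot(mn_k)$. By the Johnson--Lindenstrauss lemma, with high probability $\|G\pi(M)B^Ta_i\|^2$ approximates $\ell_i$ with relative error $1/(10q)$ for all $i$. This defines admissible estimates $\hat w_i$, each computable with one query in time $\Ot(d)$. By (T1), the step makes $\Ot(\sqrt{n(N_k+1)})$ queries.

\emph{Step~\ref{st:lev}.} Store $U$ and the vectors $B^Ta_i$ in QRAM, in time $\Ot(mn_k)$. We have $\|U\|_F=\Oc(\sqrt m)$, and the required relative error is $1/\Ot(\sqrt m)$. So (T2) gives each $\tilde\ell_i$ in time $\Ot(m)$.

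\emph{Step~\ref{st:solve}.} The vector $f=t_kb-2\sum_{i\in\Wc}\tilde w_ia_i/s_i$ satisfies $\|E^{1/2}f\|\le1$. We apply $BM^{-1}B^T$ to it using $\Ot(1)$ terms of the Neumann series, in time $\Ot(mn_k)$.

The final linear system costs $\Oc(m^{1.5}n_k)$. Thus, until some subroutine fails, all costs are bounded by functions of $\xi$. By Theorem~\ref{thm:count}, Lemma~\ref{lem:precond} and Jensen's inequality, an iteration of level $j$ has an expected cost of $\Ot(2^j\sqrt n)$ queries and $\Ot(2^j(d\sqrt n+m^2))$ time. There are $\Oc(T/2^j)$ such iterations. Summing over the $J+1$ levels gives the stated bounds in expectation.

We abort if the number of queries, the time, or the final $|\Wc|$ exceeds $100$ times its expected bound. By Markov's inequality, this happens with probability at most $0.03$. The subroutines fail with total probability at most $0.01$. Finally, (T3) removes the random string.
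\end{proof}

\section{IF-QIPM for an Embedded Model}\label{sec:embed}
We now drop the assumptions of Section~\ref{sec:ipm} and construct a starting point. Let $U_0,\bar R,\Gamma\ge1$, and suppose that $\|a_i\|\le U_0$ and $c_i\ge-U_0$ for all $i$. With $\Theta=100U_0\bar R$, consider
\begin{equation}\label{eq:embed}
\max\big\{b^Ty-\Gamma\nu:\ a_i^Ty-\nu\le c_i\ \ (1\le i\le n),\ \ \|y\|_\infty\le\bar R,\ \ 0\le\nu\le2\Theta\big\}.
\end{equation}
This problem has the form (D) in dimension $m+1$, and it satisfies the assumptions of Section~\ref{sec:ipm}. Its $2m+2$ bound constraints form the set $\Ic$. The corresponding primal problem has nonnegative variables $x,x^+,x^-,x',x''$ and reads
\[
\min\big\{c^Tx+\bar R\|x^++x^-\|_1+2\Theta x'':\ Ax+x^+-x^-=b,\ \ \|x\|_1+x'-x''=\Gamma\big\}.
\]

\begin{lemma}\label{lem:start}
For any objective vector $\bar b\ne0$ in \eqref{eq:embed}, Algorithm~\ref{alg:main} has an explicit admissible starting point with $t_0=\theta/(2\Theta\|\bar b\|)$.
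\end{lemma}
\begin{proof}
Take $(y,\nu)=(0,\Theta)$ and $E=2^{-1-1/q}\operatorname{diag}(\bar R^2,\dots,\bar R^2,\Theta^2)$. Each permanent column has weight $1/2$. Setting $p_i=w_i/\ell_i$ on $\Ic$ and $p_i=0$ elsewhere represents this $E$. The permanent columns contribute exactly $I$ to $H$, and their contributions to the first component of \eqref{eq:grad} cancel.

Every other column has $s_i\ge0.99\Theta$ and $\ell_i\le0.5001\Theta^2$. Since $\xi_i\le q/2$, its weight is at most $0.73^q$. Hence $\|g_{t_0}\|\le t_0\Theta\|\bar b\|+2n\cdot0.73^q\le\theta$.
\end{proof}

The first main theorem treats real data with a known interior point, which is the setting of \cite{AG}.

\begin{theorem}\label{thm:approx}
Suppose that $\Yc$ contains the ball of radius $r$ about a given point $y^0$, and lies in the ball of radius $R$ about $y^0$. For $\zeta>0$, let
\[
L_\zeta=\log_2(nR/r)+\log_2(2+R\|b\|/\zeta).
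\]
Given $r$, $R$ and $\zeta$, a quantum algorithm finds, with probability at least $2/3$, vectors $x$ and $y$ that are feasible for (P) and (D) and satisfy $c^Tx-b^Ty\le\zeta$. The vector $x$ has $\Ot(m)$ nonzeros. The algorithm makes $\Ot(\sqrt{mn}\,L_\zeta)$ column queries and runs in time $\Ot((d\sqrt{mn}+m^{2.5})L_\zeta)$.
\end{theorem}
\begin{proof}
The case $b=0$ is trivial. Otherwise, by translating and scaling, we may assume that $y^0=0$, $R=1$, $\|b\|=1$ and $\zeta\le0.1$. We also scale each nonzero column to unit length when it is queried, so that its $c_i$ is at least $r$. Apply Theorem~\ref{thm:impl} to \eqref{eq:embed} with $U_0=1$, $\bar R=10$ and $\Gamma=2/r$. By Theorem~\ref{thm:iter} and Lemma~\ref{lem:start}, $T=\Ot(\sqrt mL_\zeta)$.

For any feasible $(y,\nu)$, the point $\hat y=y/(1+\nu/r)$ lies in $\Yc$. Since $b^T\hat y\le1$,
\begin{equation}\label{eq:shrink}
b^Ty-\Gamma\nu\le b^T\hat y-\nu/r .
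\end{equation}
The point $(\hat y,0)$ is feasible for \eqref{eq:embed}, and the final iterate is optimal to within $\zeta$. So the final iterate has $\nu/r\le0.1$.

By Lemma~\ref{lem:balanced}(a), the final ellipsoid, scaled by $0.99$, is feasible for \eqref{eq:embed}. It is symmetric about $(y,\nu)$, so its last coordinate never exceeds $2\nu$. Its first $m$ coordinates therefore have norm at most $1.2$. It follows that each of the constraints $\pm y_l\le10$ has $\ell_i/s_i^2\le0.02$, and hence $w_i\le0.04^q\le\tau_0$.

We may thus delete these columns from $\Wc$ before applying Lemma~\ref{lem:primal}. Then $x^+=x^-=0$, so $Ax=b$. By \eqref{eq:shrink}, $c^Tx\le b^Ty-\Gamma\nu+\zeta\le b^T\hat y+\zeta$. We return $x$ and $\hat y$.
\end{proof}

The second main theorem needs no assumption on feasibility, boundedness or a starting point.

\begin{theorem}\label{thm:exact}
For integer data, there is a quantum algorithm that, with probability at least $2/3$, finds exact optimal solutions of (P) and (D) or correctly reports that none exist. It performs $\Ot(\sqrt mL)$ iterations, makes $\Ot(\sqrt{mn}\,L)$ column queries, and runs in time
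\[
\Ot\big((d\sqrt{mn}+m^{2.5})L\big).
\]
\end{theorem}
\begin{proof}
Take $U_0=m2^L$, $\bar R=2^{L+1}$ and $\Gamma=2m2^L$. If (P) and (D) have optimal solutions, then by Cramer's rule they have ones with $\|y^*\|_\infty\le2^L$ and $\|x^*\|_1\le m2^L$. These extend to an optimal pair for \eqref{eq:embed} in which $x'>0$ and the bounds on $y$ are slack. By complementary slackness, every optimal pair for \eqref{eq:embed} then has $\nu=0$ and $x^+=x^-=0$. Conversely, an optimal pair with these properties is optimal for (P) and (D). So it suffices to solve \eqref{eq:embed} and its primal exactly.

Expanding along the added row and columns bounds all subdeterminants of the data of \eqref{eq:embed} by an explicit integer $\bar\Delta=2^{\Oc(L)}$. We use two runs of Theorem~\ref{thm:impl}, each with $T=\Ot(\sqrt mL)$.

\emph{The primal solution.} Run the algorithm with $\zeta=\bar\Delta^{-2}/2$, and compute a basis for the null space of the columns in $\Wc$. For each basis vector in turn, move the primal solution along that vector or its negative, without raising the cost, until a coordinate reaches zero. Then eliminate that coordinate from the remaining basis vectors. This is Gaussian elimination in which each pivot is chosen from the current column alone. Its block recursive form takes time $\Oc(|\Wc|^{2.5})=\Ot(m^{2.5})$ by (T4).

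The result is a basic feasible solution whose cost is within $\zeta$ of the optimum. Both numbers are rationals with denominators at most $\bar\Delta$, so they are equal.

\emph{The dual solution.} We use the isolation argument of \cite{KS}. Let $\bar b=(b,-\Gamma)$ and $K=300(m+1)\bar\Delta^2$. Draw $\beta$ uniformly from $\{1,\dots,K\}^{m+1}$, and use the objective
\[
\bar b'=3(m+1)K\bar\Delta^3\,\bar b+\beta .
\]
Distinct values of an integer objective at two vertices differ by at least $\bar\Delta^{-2}$, and vertex coordinates are at most $\bar\Delta$ in absolute value. So a vertex that is optimal for $\bar b'$ is optimal for $\bar b$.

Each coordinate takes at most $3\bar\Delta^2$ values on the vertices. As a function of one $\beta_l$, the optimal value is convex and piecewise linear, so it has fewer than $3\bar\Delta^2$ breakpoints. If two optimal vertices differ in coordinate $l$, then $\beta_l$ is a breakpoint. Hence the optimal vertex is unique with probability at least $0.99$.

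Run the algorithm with $\zeta=\bar\Delta^{-5}/5$. The output is a convex combination of vertices, with total coefficient at most $\zeta\bar\Delta^2$ on the non-optimal ones. Each coordinate is therefore within $0.4\bar\Delta^{-2}$ of that of the optimal vertex, and continued fractions recover it exactly.
\end{proof}

\section{A Lower Bound in Terms of the Precision}\label{sec:lower}
We show that some dependence on $L_\zeta$ is necessary in Theorem~\ref{thm:approx}. The hard instances encode paths whose arcs are hidden in an unsorted list.

Let $m\ge3$ and $n\ge m^{13}$, and let $D,W$ be positive integers with $3WD\le m$. Put $n'=n-2m$ and $N=\lfloor n'/(2WD\ln n)\rfloor$. Then $N\ge n/(5WD\ln n)\ge W^6D^{11}$. We write $[k]=\{1,\dots,k\}$.

The \emph{nodes} are the triples $(h,j,i)$ with $h\in[W]$, $0\le j\le D$ and $i\in[N]$. The nodes $(h,0,1)$ are the \emph{roots}. An \emph{arc} $(h,j,i,g)\in\Sigma=[W]\times[D]\times[N]^2$ leads from $(h,j-1,i)$ to $(h,j,g)$. The input is a uniformly random list $f:[n']\to\Sigma$. With probability at least $1-1/n$, every node with $j<D$ has an outgoing arc in the list, and we then call $f$ \emph{good}.

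\subsection{Encoding Paths in an LO Problem}
\begin{lemma}\label{lem:encode}
Each $f$ defines an integer instance of Theorem~\ref{thm:approx} with $\zeta=1/2$ and $L_\zeta=\Oc(D\log n)$. A column query costs two queries to $f$. If $f$ is good, then any $y\in\Yc$ that is optimal to within $1/2$ reveals, for every root, the list positions of a path of length $D$ from that root.
\end{lemma}
\begin{proof}
Let $K=2n^2$. The vector $y$ consists of the coefficients of quadratic polynomials $\phi_{h,j}$, for $h\in[W]$ and $0\le j<D$, padded with unused variables. Put $\phi_{h,D}=0$. We maximize $\sum_h\phi_{h,0}(1)$ subject to $\|y\|_\infty\le K^{2D+1}$ and
\begin{equation}\label{eq:arc}
\phi_{h,j-1}(i)-\phi_{h,j}(g)\le xK^{2(D-j)+1}\qquad\text{whenever }f(x)=(h,j,i,g).
\end{equation}
We can take $y^0=0$, $r=1/2$ and $R=\sqrt mK^{2D+1}$.

Let $f$ be good. Fix $h$ and drop it from the notation. Starting at the root, always follow the outgoing arc of least list position. Let $x_1,\dots,x_D$ be these positions, and let $i_0=1,i_1,\dots,i_D$ be the nodes visited. Put $V_j=\sum_{l>j}x_lK^{2(D-l)+1}$. Adding \eqref{eq:arc} along the path gives $\phi_0(1)\le V_0$.

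Equality is attained by $\phi_j(i)=V_j-K^{2(D-j)}(i-i_j)^2$ for $j<D$. These coefficients obey the bound on $\|y\|_\infty$. After division by $K^{2(D-j)}$, constraint \eqref{eq:arc} becomes
\[
Kx_j-K^2(i-i_{j-1})^2+(g-i_j)^2\le Kx ,
\]
where the term $(g-i_j)^2$ is absent for $j=D$. If $x=x_j$, this holds with equality. If $i=i_{j-1}$ and $x\ne x_j$, it holds because $x\ge x_j+1$ and $N^2\le K$. If $i\ne i_{j-1}$, it holds because $Kn+N^2\le K^2$.

So a solution that is optimal to within $1/2$ has $\lceil\phi_0(1)\rceil=V_0$ for every $h$. The digits of $V_0$ in base $K$ give $x_1,\dots,x_D$.
\end{proof}

\subsection{The Cost of Finding the Paths}
We use Zhandry's recording method \cite{Z}, which was applied to hash chains in \cite{CFHL}. We include the parts that we need.

\begin{lemma}\label{lem:record}
Suppose that a quantum algorithm makes $T$ queries to $f$. Suppose that, with probability at least $0.6$, it outputs the positions and arcs of a path of length $D$ from every root. Then $T\ge WD\sqrt{DN}/112$.
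\end{lemma}
\begin{proof}
Since $N\ge W^6D^{11}$, we may assume that $T\le N/(W^2D^4)$.

\emph{Recording.} Purify $f$ by giving each position $x$ a register with basis $\Sigma\cup\{\bot\}$, initially in the uniform superposition $u$ over $\Sigma$. Let $\mathsf C=I-(u-\bot)(u-\bot)^*$ be the reflection that exchanges $u$ and $\bot$, and apply it to all these registers. They then start in the state $\bot$. A query at $x$ acts as $\mathsf C\mathsf O\mathsf C$ on register $x$ and the workspace, where $\mathsf O$ is controlled by the basis state of register $x$. So every basis state that occurs is a \emph{record} $\Dc$ of at most $T$ arcs. If $\Delta$ is a real diagonal operator on one register and $\Delta\bot=0$, then
\begin{equation}\label{eq:comm}
\|[\Delta,\mathsf C]\|\le2\sqrt2\,\|\Delta u\|,\qquad [\Delta,\mathsf O]=0 .
\end{equation}

\emph{A potential.} Let $\Rc$ be the set of nodes reachable from the roots along arcs of $\Dc$. Let $\Psi_h$ be the sum of $2^j$ over the nodes $(h,j,i)\in\Rc$ with first index $h$. Define
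\[
\Phi(\Dc)=\min\Big\{WD,\ \sum_h\log_2\Psi_h+\frac{|\Rc|-W}{D}\Big\}.
\]
This function vanishes on the empty record and does not decrease when an arc is added. It equals $WD$ if $\Dc$ contains a path of length $D$ from every root.

Let $\Delta$ be the increase in $\Phi$ when a uniformly random arc is added to $\Dc$. We claim that $\Ex\Delta^2\le24/(DN)$. If $\Phi(\Dc)=WD$, then $\Delta=0$. Otherwise $|\Rc|\le2WD^2$. The increase is zero unless the arc leaves a node $(h,j,i)\in\Rc$, and it leaves any given node with probability at most $1/(WDN)$.

If the head of the arc has no outgoing arc in $\Dc$, then $\Delta\le3\cdot2^j/\Psi_h+1/D$. The squares of these bounds sum over $\Rc$ to at most $18W+2|\Rc|/D^2\le22W$. Given the tail, the head has an outgoing arc with probability at most $T/N$, and in any case $\Delta\le WD$. Therefore
\[
\Ex\Delta^2\le\frac1{WDN}\Big(22W+2WD^2\cdot\frac TN\cdot W^2D^2\Big)\le\frac{24}{DN}.
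\]

\emph{Growth of the potential.} Fix the queried position $x$ and the contents of the other registers. On register $x$, the operator $\Phi$ is a constant plus a diagonal operator $\Delta$ with $\Delta\bot=0$ and $\|\Delta u\|^2\le24/(DN)$. By \eqref{eq:comm}, its commutator with $\mathsf C\mathsf O\mathsf C$ has norm at most $28/\sqrt{DN}$. So the final expectation of $\Phi$ is at most $28T/\sqrt{DN}$.

\emph{The final state.} Fix an output that lists $W$ paths at $WD$ distinct positions. Let $\Pi$ be the projection onto the states in which these registers hold the listed arcs. By \eqref{eq:comm}, the commutator of $\Pi$ with the tensor product of the reflections has norm at most $2\sqrt2\,WD/\sqrt{|\Sigma|}\le0.1$. So the record contains all $W$ paths with probability at least $(\sqrt{0.6}-0.1)^2\ge1/4$. Thus $WD/4\le28T/\sqrt{DN}$.
\end{proof}

\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. Let $m\ge3$, $n\ge m^{13}$ and $L\ge C\log n$. Suppose that, on every instance of Theorem~\ref{thm:approx} with $L_\zeta\le L$, a quantum algorithm finds with probability at least $2/3$ a point of $\Yc$ that is optimal to within $\zeta$. Then the algorithm makes
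\[
\Omega\big(\sqrt{mn\min\{L,m\}}\,/\log n\big)
\]
column queries. In particular, solving (D) exactly on all integer inputs takes $\Omega(m\sqrt n/\log n)$ queries.
\end{theorem}
\begin{proof}
Take $D=\min\{\lfloor m/3\rfloor,\lfloor L/(C\log n)\rfloor\}$ and $W=\lfloor m/(3D)\rfloor$. For $C$ large enough, the instances of Lemma~\ref{lem:encode} have $L_\zeta\le L$. Run the algorithm, decode the positions, and read them with $WD$ further queries. This succeeds with probability at least $2/3-1/n\ge0.6$. By Lemma~\ref{lem:record}, the number of column queries is $\Omega(WD\sqrt{DN})=\Omega(\sqrt{mnD/\log n})$. For the last statement, take $L=Cm\log n$.
\end{proof}

\section{Conclusion}\label{sec:concl}
Random multiplicities make the central path depend on a small and slowly changing set of columns. This yields an IF-QIPM whose query complexity is optimal in $m$ and $n$, and whose running time contains no condition number and no bound on the norm of the solution. The QLSA is applied only to matrices of constant condition number, and iterative refinement is not needed. Table~\ref{tab:cmp} compares the bounds.

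\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Algorithm & Column queries & Time\\
\hline
IR-IF-QIPM \cite{MFWT} & $n$ & $n^{2.5}\kappa_Q^2\|Q\|\omega^5$\\
IR-AE-QIPM, as reported in \cite{MWSYT} & $n$ & $n^{1.5}\kappa_0+n^2$\\
Classical IPM \cite{BLLSSSW} & $n$ & $mn+m^{2.5}$\\
Lewis weight QIPM \cite{AG} & $m^5\sqrt n$ & $\sqrt n\,\operatorname{poly}(m)$\\
Cutting planes with Grover search \cite{AG,LSW} & $m\sqrt n$ & $dm\sqrt n+m^3$\\
\hline
Theorems~\ref{thm:approx} and~\ref{thm:exact} & $\sqrt{mn}$ & $d\sqrt{mn}+m^{2.5}$\\
Lower bound \cite{AG,vAGGW} & $\sqrt{mn}$ & \\
\hline
\end{tabular}
\caption{Complexity of solving LO problems. Factors polynomial in $L$ and $\log n$ are omitted.}\label{tab:cmp}
\end{table}

Two questions remain open. First, the dependence of the query complexity on the precision is not determined. For $n\ge m^{13}$ and $L\le m$, Theorems~\ref{thm:approx} and~\ref{thm:lower} place it between $\sqrt L$ and $L$. Second, we do not know whether the term $m^{2.5}$ can be lowered to the cost of matrix multiplication. For nearly square problems our time bound does not improve on \cite{CLS}, nor on the bound reported in \cite{MWSYT} when $\kappa_0$ is small.

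Our time bounds assume QRAM and unit-cost arithmetic. The constants were chosen to simplify the proofs, and we report no numerical experiments.

\end{document}
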